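\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
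\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fc}{\mathfrak c}
\newcommand{\e}{\varepsilon}
\newcommand{\rs}{\restriction}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\OCAT}{\mathsf{OCA}_{\mathrm T}}
\newcommand{\OCAs}{\mathsf{OCA}^{\#}}
\newcommand{\PNF}{\cP(\bbN)/\Fin}
\newcommand{\ess}[1]{\|#1\|_{\mathrm e}}

\title[Rigidity of ultrapowers]{Rigidity of Ultrapowers and of Reduced Products over Arbitrary Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Todor\v cevi\'c's Open Colouring Axiom, $\mathsf{OCA}_{\mathrm T}$, implies rigidity of ultrapowers, for every ultrafilter on $\mathbb N$. Ultrapowers of the real field with a predicate for the integers have no automorphisms other than the identity, all automorphisms of ultrapowers of $\mathrm{Sym}(\mathbb N)$ are inner, and all automorphisms of ultrapowers of $\mathcal P(\mathbb N)/\mathrm{Fin}$ are trivial. For each of these structures, and also for $\mathcal B(H)$ and the Calkin algebra, two ultrapowers are isomorphic only if the ultrafilters are. For the three discrete structures we describe all isomorphisms between reduced powers over arbitrary ideals on $\mathbb N$, with no definability assumption.
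\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about what can be recovered from an ultrapower. Given a structure $\cM$ and an ultrafilter $\cU$ on $\bbN$, we ask two questions.
\begin{enumerate}
\item Does the isomorphism type of $\cM^\cU$ determine $\cU$?
\item Is every automorphism of $\cM^\cU$ an ultraproduct of automorphisms of $\cM$?
\end{enumerate}
Both have analogues for reduced products over any ideal. In that generality they are instances of the two problems with which De Bondt, Farah, and Vignati open \cite{DFV}.

Two extreme cases are classical. If $\cM$ is infinite and every relation on it is named in the language, then both answers are positive in ZFC (see \cite{Blass}, and \cite{Enayat} for the reals). If the language is countable, $\cM$ is infinite of cardinality at most~$\fc$, and the Continuum Hypothesis, CH, holds, then all nonprincipal ultrapowers of $\cM$ are saturated. They are therefore isomorphic, and each has $2^\fc$ automorphisms (\cite{CK}).

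Less is known when CH fails. A countable structure with unstable theory then has $2^\fc$ nonisomorphic ultrapowers (\cite{FaSh}), but this does not say which of them are isomorphic. Shelah used forcing to construct special ultrafilters for which all isomorphisms between certain ultraproducts of countable structures are ultraproducts of isomorphisms (\cite{ShII,ShIII}).

Forcing axioms have been very effective for quotients over \emph{definable} ideals. The triviality of all automorphisms of $\PNF$ was shown to be consistent in \cite{ShProper}. It was derived from the Proper Forcing Axiom in \cite{ShSte}, from $\OCAT$ and Martin's Axiom in \cite{Ve}, and from $\OCAT$ alone in \cite{DFV}. There are analogous theorems for many $F_{\sigma\delta}$ ideals (\cite{FaAQ,FaBiba}), for the Calkin algebra (\cite{FaCalkin}), and for reduced products of countable fields, orders, and graphs over $\Fin$ (\cite{DFV}); see the survey \cite{FGVV}. These proofs approximate the ideal by closed sets, and they do not apply to maximal ideals.

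There is also a real obstruction. Martin's Axiom gives an ultrafilter for which the ultrapower of every countable structure is saturated (\cite{ER}), so no countably infinite structure can be rigid in all of its ultrapowers under the usual forcing axioms. We show that the situation is entirely different for some familiar structures of cardinality $\fc$.

An isomorphism $\Phi\colon\prod_n\cM_n/\cI\to\prod_n\cN_n/\cJ$ is \emph{trivial} if it has a lifting
\[
a\mapsto\bigl(\theta_j(a(h(j)))\bigr)_j ,
\]
where $h$ is a Rudin--Keisler isomorphism and each $\theta_j\colon\cM_{h(j)}\to\cN_j$ is an isomorphism. The condition on $h$ means that it is a bijection from a set whose complement is in $\cJ$ onto a set whose complement is in $\cI$, and that $S\in\cI$ if and only if $h^{-1}[S]\in\cJ$. We write $\cU\cong\cV$ if the dual ideals of the ultrafilters $\cU$ and $\cV$ are Rudin--Keisler isomorphic.

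\begin{thm}\label{T.ultra}
Assume $\OCAT$. Let $\cM$ be the Boolean algebra $\PNF$, the structure $(\bbR,+,\cdot,\bbZ)$, or the group $\Sym(\bbN)$. For all ultrafilters $\cU$ and $\cV$ on $\bbN$, every isomorphism $\cM^\cU\to\cM^\cV$ is trivial. In particular:
\begin{enumerate}
\item $\cM^\cU\cong\cM^\cV$ if and only if $\cU\cong\cV$.
\item Every automorphism of $(\PNF)^\cU$ is induced by a sequence of bijections between cofinite subsets of $\bbN$.
\item The identity is the only automorphism of the hyperreal field $\bbR^\cU$ that preserves $\bbZ^\cU$.
\item Every automorphism of $\Sym(\bbN)^\cU$ is inner.
\end{enumerate}
\end{thm}

When $\cU$ is principal, (2) is the theorem of \cite{DFV} on automorphisms of $\PNF$. We are not aware of an earlier result in which a forcing axiom implies rigidity of a nonprincipal ultrapower. Maximality of the ideal is not essential.

\begin{thm}\label{T.ideals}
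Assume $\OCAT$. Let $\cM$ be $(\bbR,+,\cdot,\bbZ)$ or $\Sym(\bbN)$. For arbitrary proper ideals $\cI$ and $\cJ$ on $\bbN$, every isomorphism $\cM^\bbN/\cI\to\cM^\bbN/\cJ$ is trivial.
\end{thm}

This is a special case of Theorem~\ref{T.coded}, which applies to reduced products of structures that are coded by their own copy of second-order arithmetic.

In the next result $H$ is the separable infinite-dimensional Hilbert space, $\cQ(H)$ is the Calkin algebra, and the ultrapowers are norm ultrapowers. Under CH all nonprincipal ultrapowers of either algebra are isomorphic (\cite[Corollary~4.14]{FHS}).

\begin{thm}\label{T.Calkin}
Assume $\OCAT$. For ultrafilters $\cU$ and $\cV$ on $\bbN$,
\[
\cB(H)^\cU\cong\cB(H)^\cV\iff\cQ(H)^\cU\cong\cQ(H)^\cV\iff\cU\cong\cV .
\]
\end{thm}

The reduced power $(\PNF)^\bbN/\cI$ is the quotient of $\cP(\bbN^2)$ by the ideal $\cI\otimes\Fin$ of all $X$ such that $\{i\mid X_i\text{ is infinite}\}\in\cI$. Here $X_i=\{n\mid (i,n)\in X\}$ is the $i$-th \emph{column} of $X$. Theorems~\ref{T.ultra} and~\ref{T.ideals} are deduced from the following lifting theorem.

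\begin{thm}\label{T.main}
Assume $\OCAT$. For arbitrary proper ideals $\cI$ and $\cJ$ on $\bbN$, every isomorphism $\cP(\bbN^2)/(\cI\otimes\Fin)\to\cP(\bbN^2)/(\cJ\otimes\Fin)$ is induced by a Rudin--Keisler isomorphism between $\cJ\otimes\Fin$ and $\cI\otimes\Fin$.
\end{thm}

The proof follows the usual plan of finding local liftings and then uniformizing them. The first colouring descends from Veli\v ckovi\'c's \cite[Lemma~2.2]{Ve} and from its operator version in \cite{FaCalkin}. The axiom $\OCAs$, and its use to build an almost disjoint family, come from \cite[\S3]{DFV}.

What is new is the treatment of $\cJ$. We attach a $\cJ$-positive set $Z$ to each point of the space being coloured, and the $n$-th colouring asks for a conflict in \emph{every} coordinate $j<n$ common to the two attached sets. The outcome is that every positive set contains a good coordinate, which means that $\cJ$-almost all coordinates are good. The complexity of $\cJ$ plays no role. This leaves countably many candidate liftings in each coordinate, and the correct one depends on the set being lifted. We remove this dependence using Baire category and the surjectivity of the isomorphism.

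\subsubsection*{Structure of the paper}
In \S\ref{S.OCA} we fix notation and recall $\OCAs$. Local liftings are constructed in \S\ref{S.local} and uniformized in \S\ref{S.unif}, which proves Theorem~\ref{T.main}. Theorems~\ref{T.ultra} and~\ref{T.ideals} are proved in \S\ref{S.app}, and Theorem~\ref{T.Calkin} in \S\ref{S.Calkin}. Open problems are in \S\ref{S.remarks}.

\section{Open Colouring Axioms and almost disjoint families}\label{S.OCA}

All ideals are proper. They need not be definable, and they need not include $\Fin$. We write $(\forall^\cJ j)\,P(j)$, or say that $P(j)$ holds for \emph{almost all} $j$, if $\{j\mid\neg P(j)\}\in\cJ$. Sets outside $\cJ$ are \emph{positive}. Thus
\begin{equation}\label{eq.pos}
(\forall^\cJ j)\,P(j)\iff\text{every positive set contains some $j$ such that $P(j)$.}
\end{equation}
For an ultrafilter $\cV$ we say `for $\cV$-most $j$', and we put $h(\cV)=\{S\mid h^{-1}[S]\in\cV\}$. Symmetric difference is denoted by $+$, equality modulo finite by $=^*$, and $m=\{0,\dots,m-1\}$. Throughout, $D$ is a countably infinite set.

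The axiom $\OCAT$ of \cite{To} asserts that an open graph on a separable metrizable space is countably chromatic or has an uncountable clique. We use it only through the following theorem, whose conclusion is the axiom $\OCAs$. For distinct $a,b\in2^\bbN$ let $a\wedge b$ be their longest common initial segment. A \emph{splitting node} of $T\subseteq 2^\bbN$ is a node $a\wedge b$ with $a,b\in T$ distinct.

\begin{theorem}[{\cite[Theorem~3.3]{DFV}}, after \cite{Moore}]\label{T.sharp}
Assume $\OCAT$. Let $\cX$ be a separable metrizable space. For each $n$ let $\cO_n$ be a countable family of symmetric open subsets of $\cX^2$ disjoint from the diagonal, such that the sets $K_n=\bigcup\cO_n$ are decreasing. Then one of the following holds.
\begin{enumerate}
\item $\cX=\bigcup_n\cX_n$, where $\cX_n^2\cap K_n=\emptyset$ for all $n$.
\item There are an uncountable $T\subseteq2^\bbN$, an injection $f\colon T\to\cX$, and sets $O_u\in\cO_{|u|}$ for the splitting nodes $u$ of $T$, such that $(f(a),f(b))\in O_{a\wedge b}$ for all distinct $a,b\in T$.
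\end{enumerate}
\end{theorem}

\begin{definition}
A \emph{tree-like family} on $D$ is a family of the form
\[
A_x=\bigcup_nJ(x\rs n),\qquad x\in2^\bbN,
\]
where the sets $J(t)\subseteq D$, for $t\in2^{<\bbN}$, are finite and pairwise disjoint. A hereditary family $\cA\subseteq\cP(D)$ is \emph{thick} if, for every tree-like family, it contains $A_x$ for all but countably many $x$.
\end{definition}

\begin{lemma}\label{L.thick}
Let $\cA\subseteq\cP(D)$ be thick.
\begin{enumerate}
\item Given pairwise disjoint finite sets $F_i\subseteq D$, for $i\in\bbN$, some member of $\cA$ includes infinitely many of them.
\item Given countably many infinite subsets of $D$, some member of $\cA$ has infinite intersection with each of them.
\item If $D=\bbN^2$, then every $X\subseteq D$ includes a tree-like family such that $(A_x)_i$ is infinite whenever $X_i$ is. Hence every $(\cI\otimes\Fin)$-positive set has a positive subset in $\cA$.
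\end{enumerate}
\end{lemma}

\begin{proof}
For (1), re-index the $F_i$ by $2^{<\bbN}$. For (2), apply (1) to sets $F_i$ that meet the first $i$ of the given sets. For (3), let $J(t)\subseteq X$ contain a point of the $i$-th column for every $i<|t|$ such that $X_i$ is infinite.
\end{proof}

\begin{lemma}\label{L.separate}
Let $e$ and $e'$ be finite-to-one partial functions from $\bbN$ to $D$, and let $B\subseteq D$. If $e^{-1}\{d\}\neq e'^{-1}\{d\}$ for infinitely many $d\in B$, then $e^{-1}[X]\neq^*e'^{-1}[X]$ for comeager many $X\subseteq B$.
\end{lemma}

\begin{proof}
For infinitely many $n$, one of the functions takes a value in $B$ at $n$ and the other is undefined or takes a different value. These values leave every finite set as $n$ grows. Hence, for each $k$, the two preimages differ at some $n\geq k$ for a dense open set of $X$.
\end{proof}

\begin{lemma}\label{L.Katetov}
Let $\cI$ and $\cJ$ be ideals on $D$. Suppose that $X\mapsto h^{-1}[X]$ and $X\mapsto h'^{-1}[X]$ induce mutually inverse isomorphisms between $\cP(D)/\cI$ and $\cP(D)/\cJ$. Then $h'\circ h$ and $h\circ h'$ are the identity outside sets in the respective ideals, and $h$ restricts to a Rudin--Keisler isomorphism. This applies in particular to ultrafilters such that $h(\cV)=\cU$ and $h'(\cU)=\cV$.
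\end{lemma}

\begin{proof}
Let $f$ be one of the two compositions. By \cite{Kat}, the set of points moved by $f$ is a union of three sets $X$ such that $X\cap f^{-1}[X]=\emptyset$. Since $f$ induces the identity on the quotient, each of them belongs to the ideal. Finally, $h$ maps the fixed points of $h'\circ h$ bijectively onto the fixed points of $h\circ h'$.
\end{proof}

\section{Local liftings}\label{S.local}

\subsection{Countably many Borel functions}
We state the first step for projections, so that it can be used again in \S\ref{S.Calkin}. Let $H=\ell_2(\bbN)$, with standard basis $(\delta_n)$. For $Y\subseteq\bbN$ let $P_Y$ be the projection onto $\ell_2(Y)$, and let $Q_n=P_{\bbN\setminus n}$. The essential norm satisfies
\[
\ess a=\lim_n\|aQ_n\|=\lim_n\|Q_naQ_n\|.
\]
The unit ball $\cB_1$ of $\cB(H)$ carries the weak operator topology, which is compact and metrizable. On the projections it agrees with the strong operator topology. The norm is lower semicontinuous in both topologies.

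\begin{proposition}\label{P.Borel}
Assume $\OCAT$. Let $\cJ$ be an ideal on $\bbN$. Let $p_j(X)$, for $j\in\bbN$ and $X\subseteq D$, be projections such that for all $X,Y\subseteq D$ and $\eta>0$,
\begin{equation}\label{eq.mult}
(\forall^\cJ j)\quad\ess{p_j(X)p_j(Y)-p_j(X\cap Y)}<\eta .
\end{equation}
Fix a tree-like family $(A_x)$ and $\e>0$. Then for all but countably many $x$ there is a countable set $\cT$ of Borel maps $\cP(A_x)\to\cB_1$ such that for comeager many $X\subseteq A_x$,
\[
(\forall^\cJ j)(\exists\Theta\in\cT)\quad\ess{p_j(X)-\Theta(X)}<2\e .
\]
\end{proposition}

\begin{proof}
Let $\cX$ be the set of triples $\xi=(x,X,Z)$ such that $X\subseteq A_x$ and $Z$ is $\cJ$-positive. Write $p_j^\xi=p_j(A_x)$ and $q_j^\xi=p_j(X)$. Give $\cX$ the coarsest topology in which $x$, $X$, $Z$, and all $p^\xi_j$ and $q^\xi_j$ depend continuously on $\xi$. It is separable and metrizable. Let $K_n$ be the set of pairs $\xi=(x,X,Z)$, $\xi'=(x',X',Z')$ such that
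\begin{enumerate}
\item[(a)] $x\neq x'$ and $X\cap A_{x'}=X'\cap A_x$, and
\item[(b)] $\|Q_n(p_j^{\xi'}q_j^\xi-q_j^{\xi'}p_j^\xi)Q_n\|>\e$ for every $j\in Z\cap Z'\cap n$.
\end{enumerate}
Taking adjoints shows that $K_n$ is symmetric. Condition (a) is open because the finite set $A_x\cap A_{x'}$ is locally constant where $x\neq x'$. Condition (b) is open because multiplication is strongly continuous on bounded sets. Also $K_{n+1}\subseteq K_n$. Apply Theorem~\ref{T.sharp} with $\cO_n=\{K_n\}$.

Suppose that the second alternative holds. Let $B$ be the union of the second coordinates of the members of $f[T]$. By (a), $B\cap A_x=X$ for every $\xi=(x,X,Z)$ in $f[T]$. By \eqref{eq.mult}, each such $\xi$ has some $j\in Z$ and $m$ such that
\[
\|(p_j(B)p_j^\xi-q_j^\xi)Q_m\|<\e/2 .
\]
The same $j$ and $m$ work for uncountably many $\xi$. Among these are $\xi=f(a)$ and $\xi'=f(b)$ with $n=|a\wedge b|>\max(j,m)$. We have
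\[
p_j^{\xi'}q_j^\xi-q_j^{\xi'}p_j^\xi
=p_j^{\xi'}\bigl(q_j^\xi-p_j(B)p_j^\xi\bigr)+\bigl(p_j(B)p_j^{\xi'}-q_j^{\xi'}\bigr)^*p_j^\xi .
\]
The compression of this operator by $Q_n$ has norm less than $\e$, contradicting (b).

Thus the first alternative holds. After refining it, $\cX$ is a union of countably many sets $\cY$, each of which comes with $n$ and $s\subseteq n$ such that $\cY^2\cap K_n=\emptyset$ and $Z\cap n=s$ for all $(x,X,Z)\in\cY$. In each $\cY$ fix an enumerated countable dense set $\cD$. Let $x$ be any point that is not the first coordinate of a member of one of these dense sets. We show that $x$ is as required.

Fix $\cY$, with its $n$, $s$, and $\cD$, and a metric for the topology on the projections. For $k\geq1$ let $\cD_k$ be the set of $\xi'\in\cD$ such that $p_j^{\xi'}$ is within $1/k$ of $p_j(A_x)$ for all $j\in s$. For $\xi'=(x',X',Z')\in\cD$ the set
\[
[\xi']=\{X\subseteq A_x\mid X\cap A_{x'}=X'\cap A_x\}
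\]
is clopen. Let $U_k=\bigcup\{[\xi']\mid\xi'\in\cD_k\}$.

If $(x,X,Z)\in\cY$, then $X$ is in the closure of $U_k$. Indeed, for every finite $E\subseteq A_x$, density gives $\xi'\in\cD_k$ such that $E\subseteq A_{x'}$ and $X'\cap E=X\cap E$. Then $(X'\cap A_x)\cup(X\setminus A_{x'})$ belongs to $[\xi']$ and agrees with $X$ on $E$.

For $X\in\bigcap_kU_k$ let $\xi_k(X)$ be the first $\xi'\in\cD_k$ such that $X\in[\xi']$. The cluster points of the sequence $\bigl((q_j^{\xi_k(X)})_{j\in s}\bigr)_k$ in $\cB_1^s$ form a nonempty compact set, which depends on $X$ in a Borel way. We can therefore select a cluster point $(w_j(X))_{j\in s}$ as a Borel function of $X$ (\cite[12.13]{Ke}). For $j\in s$ put $\Theta_{\cY,j}(X)=w_j(X)p_j(A_x)$, and extend this map by $0$ to $\cP(A_x)$. Let $\cT$ be the set of all $\Theta_{\cY,j}$.

The boundaries of the open sets $U_k$, for all $\cY$ and $k$, have meager union. Take $X\subseteq A_x$ outside this union and a positive set $Z$, and choose $\cY$ containing $\xi=(x,X,Z)$. Then $X\in\bigcap_kU_k$. Each pair $(\xi,\xi_k(X))$ satisfies (a), so (b) fails for some $j\in s$. Pass to a subsequence along which this $j$ is constant and $q_j^{\xi_k(X)}\to w_j(X)$. Since $p_j^{\xi_k(X)}\to p_j(A_x)$, in the limit we obtain
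\[
\|Q_n(p_j(A_x)p_j(X)-\Theta_{\cY,j}(X))Q_n\|\leq\e .
\]
This $j$ belongs to $Z$. Since $Z$ was arbitrary, \eqref{eq.pos} and \eqref{eq.mult} complete the proof.
\end{proof}

\subsection{From Borel functions to completely additive liftings}
Let $\psi\colon\cP(D)\to(\PNF)^\bbN/\cJ$ be a homomorphism. For each $X\subseteq D$ fix a sequence $(\psi_j(X))_j$ of subsets of $\bbN$ that represents $\psi(X)$.

\begin{definition}
We say that $\psi$ is \emph{trivial on} $A\subseteq D$ if there are finite-to-one partial functions $e_j$ from $\bbN$ to $A$ such that every $X\subseteq A$ satisfies $(\forall^\cJ j)\ \psi_j(X)=^*e_j^{-1}[X]$. Let $\cA(\psi)$ be the family of all such $A$.
\end{definition}

The family $\cA(\psi)$ is hereditary. It is also closed under finite unions: if $A$ and $B$ are disjoint, then $\psi_j(A)\cap\psi_j(B)$ is finite for almost all $j$, and the witnesses can be joined.

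We use the following language for Baire category arguments. Suppose that $A$ is a countably infinite set, identified with $\bbN$, and that $M$ is a countable elementary submodel of a large enough $H_\kappa$ that contains $A$. A point of $\cP(A)$ or $\cP(A)^2$ is \emph{generic} if it belongs to every comeager set in $M$. Let $G_m=\cP(A\setminus m)$. The cosets $X+G_m$ are the basic open sets, and a \emph{box} is a set $(X+G_m)\times(Y+G_m)$.
\begin{enumerate}
\item[(G1)] A Borel set in $M$ that contains a generic point is comeager in some basic neighbourhood of that point.
\item[(G2)] If $(X,Y)$ is generic, then so are $X$, $Y$, $X+Y$, and $X\cap Y$.
\item[(G3)] If $X$ is generic, then $(X,Y)$ is generic for comeager many $Y$.
\end{enumerate}
These follow, respectively, from the Property of Baire, from the fact that the four maps are continuous and open, and from the Kuratowski--Ulam theorem (\cite[\S8]{Ke}). We also use that every subset of $A$ is a sum of two members of any given comeager set.

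\begin{proposition}\label{P.local}
Assume $\OCAT$. If $\psi$ is surjective, then $\cA(\psi)$ is thick.
\end{proposition}

\begin{proof}
The range of $\psi$ is atomless, so $\psi$ vanishes on finite sets and these belong to $\cA(\psi)$. Given a tree-like family, apply Proposition~\ref{P.Borel} to $p_j(X)=P_{\psi_j(X)}$ and $\e=1/8$. Let $A=A_x$ be an infinite set that satisfies its conclusion. It suffices to prove that $A\in\cA(\psi)$.

If $\ess{P_Y-a}<1/2$, then $Y=^*\{n\mid\operatorname{Re}\langle a\delta_n,\delta_n\rangle>1/2\}$. Allowing for finite changes, we obtain a countable set $\cT$ of Borel maps $\cP(A)\to\cP(\bbN)$ such that
\[
(\forall^\cJ j)(\exists\Theta\in\cT)\quad\psi_j(X)=\Theta(X)
\]
for all $X$ in some comeager set. Choose $M$ containing $A$, $\cT$, and this comeager set.

Call $L\colon\cP(A)\to\cP(\bbN)$ \emph{linear} if it is a continuous homomorphism for $+$. The first claim is an instance of the familiar automatic continuity argument for group homomorphisms.

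\begin{claim}\label{C.lin}
If $(X,Y)$ is generic, then for almost all $j$ there is a linear $L\in M$ such that $\psi_j(X)+L(X)$ and $\psi_j(Y)+L(Y)$ belong to $M$.
\end{claim}

\begin{proof}
By (G2), for almost all $j$ there are Borel maps $\Theta_1,\Theta_2,\Theta_3\in M$ such that $\psi_j(X)=\Theta_1(X)$, $\psi_j(Y)=\Theta_2(Y)$, and
\[
\Theta_1(X)+\Theta_2(Y)=\Theta_3(X+Y).
\]
By (G1), this identity holds on a comeager subset of a box $(X+G_m)\times(Y+G_m)$. Fix $g\in G_m$ and compare the identity at $(X'+g,Y')$ and at $(X',Y'+g)$. For comeager many $(X',Y')$ in the box we get
\[
\Theta_1(X'+g)+\Theta_1(X')=\Theta_2(Y'+g)+\Theta_2(Y').
\]
By the Kuratowski--Ulam theorem, both sides are equal to a constant $L(g)$ on comeager subsets of the two cosets. The map $L$ is additive. It is continuous because $\Theta_1$ is continuous on a comeager set, so that $g_k\to g$ implies $\Theta_1(X'+g_k)\to\Theta_1(X'+g)$ for comeager many $X'$. Extend it by $L(X')=L(X'\setminus m)$. Then $L$ is linear and belongs to $M$.

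For each $g\in G_m$, the map $\Theta_1+L$ takes the same value at $X'$ and $X'+g$ for comeager many $X'\in X+G_m$. By the Kuratowski--Ulam theorem again, it is constant on a comeager subset of $X+G_m$. The constant is in $M$, and it is the value at the generic point $X$. The same argument applies to $\Theta_2+L$.
\end{proof}

\begin{claim}\label{C.one}
There are linear maps $L_j\in M$ such that every $X\subseteq A$ satisfies $(\forall^\cJ j)\ \psi_j(X)+L_j(X)\in M$.
\end{claim}

\begin{proof}
Fix a generic $X_0$. By (G3) and Claim~\ref{C.lin} we can choose linear $L_j\in M$ such that $\psi_j(X_0)+L_j(X_0)\in M$ for almost all $j$. Suppose that $(X_0,Y)$ is generic, and let $L$ be given for this pair and $j$ by Claim~\ref{C.lin}. Then $(L+L_j)(X_0)\in M$. By (G1), $L+L_j$ is constant on a nonempty open set. Its range is therefore finite, and it is included in $M$. Thus $\psi_j(Y)+L_j(Y)\in M$ for almost all $j$. By (G3), every $X\subseteq A$ is a sum of two such sets $Y$.
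\end{proof}

There are finite sets $F_{j,n}\subseteq A$ such that $L_j(X)(n)=\sum_{d\in F_{j,n}}X(d)$ modulo $2$. Surjectivity is used in the following claim.

\begin{claim}\label{C.onto}
For almost all $j$, the set $\{n\in\psi_j(A)\mid F_{j,n}\subseteq m\}$ is finite for every $m$.
\end{claim}

\begin{proof}
Otherwise, for each $j$ in a positive set $Z$ one of these sets, $E_j$, is infinite. The family $\{(L_j(X)+c)\cap E_j\mid X\subseteq A,\ c\in M\cap\cP(\bbN)\}$ is countable. Choose $Y_j\subseteq E_j$ that is not equal modulo finite to any of its members, and let $Y_j=\emptyset$ for $j\notin Z$. The sequence $(Y_j)$ represents $\psi(X)$ for some $X$. Since $\psi(X)\leq\psi(A)$, we may assume $X\subseteq A$. This contradicts Claim~\ref{C.one}.
\end{proof}

For $j$ as in Claim~\ref{C.onto} and $n\in\psi_j(A)$ with $F_{j,n}\neq\emptyset$, let $e_j(n)=\max F_{j,n}$. This function is finite-to-one. For the remaining $j$ let $e_j$ be empty.

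Suppose that $(X,Y)$ is generic. By Claim~\ref{C.one}, for almost all $j$ there are $a,b,c\in M$ such that $\psi_j(X)=L_j(X)+a$ and
\[
(L_j(X)+a)\cap(L_j(Y)+b)=L_j(X\cap Y)+c .
\]
This identity defines a closed set in $M$, so it holds throughout a box $(X+G_m)\times(Y+G_m)$. For all but finitely many $n\in\psi_j(A)$, the set $F=F_{j,n}\setminus m$ is nonempty. The $n$-th bit of the identity says that
\[
\Bigl(\alpha+\sum_{d\in F}x_d\Bigr)\Bigl(\beta+\sum_{d\in F}y_d\Bigr)=\gamma+\sum_{d\in F}x_dy_d
\]
for all $x_d,y_d\in\bbZ/2\bbZ$. Here $\alpha,\beta,\gamma$ are constants and $\psi_j(X)(n)=\alpha+\sum_{d\in F}X(d)$. Comparing the coefficients of these multilinear polynomials gives $|F|=1$ and $\alpha=0$. Hence $\psi_j(X)(n)=X(e_j(n))$.

Since $\psi(X)\leq\psi(A)$, we have shown that $\psi_j(X)=^*e_j^{-1}[X]$ for almost all $j$, for every generic $X$. By additivity this holds for every $X\subseteq A$.
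\end{proof}

\section{Proof of Theorem~\ref{T.main}}\label{S.unif}

\subsection{Uniformization}

\begin{proposition}\label{P.unif}
Assume $\OCAT$. Let $\psi\colon\cP(D)\to(\PNF)^\bbN/\cJ$ be a homomorphism such that $\cA=\cA(\psi)$ is thick. Then there are functions $\gamma_j\colon D\to\Fin$ such that every $X\in\cA$ satisfies
\[
(\forall^\cJ j)\quad\psi_j(X)=^*\bigcup_{d\in X}\gamma_j(d).
\]
\end{proposition}

\begin{proof}
Identify $D$ with $\bbN$. For $A\in\cA$ fix witnesses $e_j^A$, and let $g^A_j(d)=(e^A_j)^{-1}\{d\}$. Put
\[
\Diff_j(A,B)=\{d\in A\cap B\mid g_j^A(d)\neq g_j^B(d)\}.
\]
By Lemma~\ref{L.separate}, a single $X\subseteq A\cap B$ satisfies $(e_j^A)^{-1}[X]\neq^*(e_j^B)^{-1}[X]$ for all $j$ such that $\Diff_j(A,B)$ is infinite. Hence for all $A,B\in\cA$,
\begin{equation}\label{eq.coh}
(\forall^\cJ j)\quad\Diff_j(A,B)\text{ is finite.}
\end{equation}

Let $\cX$ be the set of pairs $(A,Z)$ such that $A\in\cA$ and $Z$ is $\cJ$-positive. Give it the coarsest topology in which $A$, $Z$, and all $g^A_j(d)$ are continuous, where $\Fin$ is discrete. Let $l_n=n+n4^{n+1}$. For $s\subseteq n$ and sets $E_j\subseteq D$ of size $l_n$, for $j\in s$, consider the set of pairs of distinct points $(A,Z)$, $(A',Z')$ such that
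\[
Z\cap Z'\cap n=s\quad\text{and}\quad E_j\subseteq\Diff_j(A,A')\text{ for all }j\in s .
\]
Let $\cO_n$ be the countable family of all these open sets. Its union $K_n$ consists of the pairs of distinct points such that $|\Diff_j(A,A')|\geq l_n$ for all $j\in Z\cap Z'\cap n$. Thus Theorem~\ref{T.sharp} applies.

\begin{claim}
The second alternative of Theorem~\ref{T.sharp} fails.
\end{claim}

\begin{proof}
Suppose that it holds, and write $f(a)=(A^a,Z^a)$. For a splitting node $u$, let $s_u$ and $E_{u,j}$ be the data that define $O_u$. Since $\sum_{k\leq n}k4^k\leq n4^{n+1}$, by recursion on $|u|$ we can choose pairwise distinct points
\[
d(u,j,t)\in E_{u,j}\setminus|u|,\qquad\text{for }j\in s_u\text{ and }t\in\{0,1\}^{|u|}.
\]
The sets $J(t)=\{d(u,j,t)\mid |u|=|t|,\ j\in s_u\}$ define a tree-like family, each of whose members meets every $E_{u,j}\setminus|u|$. Let $C$ be a member that belongs to $\cA$.

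By \eqref{eq.coh}, each $a\in T$ has some $j\in Z^a$ and $m$ such that $\Diff_j(A^a,C)\subseteq m$. Uncountably many $a$ share the same $j$ and $m$. Take two of them, $a$ and $b$, such that $u=a\wedge b$ has length greater than $j$ and $m$. Then $j\in s_u$. A point $d\in(C\cap E_{u,j})\setminus|u|$ belongs to $\Diff_j(A^a,A^b)$, yet $g_j^{A^a}(d)=g_j^C(d)=g_j^{A^b}(d)$. This is a contradiction.
\end{proof}

Since the $K_n$ decrease, we may refine the first alternative and increase the index $n$ of each piece beyond $\min Z$. We obtain a cover of $\cX$ by countably many sets $\cY$, each with some $n$ and a nonempty $s\subseteq n$, such that $Z\cap n=s$ for all $(A,Z)\in\cY$ and
\begin{equation}\label{eq.hom}
(A,Z),(A',Z')\in\cY\ \Longrightarrow\ (\exists j\in s)\ |\Diff_j(A,A')|<l_n .
\end{equation}
Call $\cY$ \emph{wide} if there is $m$ such that for every $k$ some $(B_k,Z_k)\in\cY$ satisfies $[m,k)\subseteq B_k$.

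Fix a nonprincipal ultrafilter $\cW$ on $\bbN$. For a wide $\cY$, fix $m$ and $(B_k)$ as above. For $j\in s$ let $\gamma_{\cY,j}(d)$ be the value taken by $g_j^{B_k}(d)$ for $\cW$-most $k$, if there is one, and $\emptyset$ otherwise. Let $\Gamma$ be the countable set of all $\gamma_{\cY,j}$.

Suppose that $(A,Z)$ belongs to a wide $\cY$. By \eqref{eq.hom}, some $j\in s$ satisfies $|\Diff_j(A,B_k)|<l_n$ for $\cW$-most $k$. Every $d\in A\setminus m$ such that $g^A_j(d)\neq\gamma_{\cY,j}(d)$ belongs to $\Diff_j(A,B_k)$ for $\cW$-most $k$, so there are fewer than $l_n$ such $d$. Thus for some $j\in Z$, the function $g_j^A$ agrees with a member of $\Gamma$ at all but finitely many points of $A$.

List the sets $\cY$ that are not wide. Also list the infinite sets of the form $\{d\mid\gamma(d)\neq\gamma'(d)\}$, for $\gamma,\gamma'\in\Gamma$. Choose disjoint finite intervals $F_i$ such that $F_i$ meets the first $i$ sets of the second list, and $F_i\not\subseteq A$ whenever $(A,Z)$ belongs to one of the first $i$ sets of the first list. By Lemma~\ref{L.thick}, some $A_*\in\cA$ includes infinitely many $F_i$.

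Let $A\in\cA$ include $A_*$. For each positive $Z$, the pair $(A,Z)$ can belong only to wide sets. By \eqref{eq.pos}, for almost all $j$ the function $g_j^A$ agrees with some $\gamma^A_j\in\Gamma$ at all but finitely many points of $A$. Let $\gamma_j=\gamma_j^{A_*}$, with an arbitrary choice for the exceptional $j$. By \eqref{eq.coh}, for almost all $j$ the functions $\gamma_j^A$ and $\gamma_j$ differ at only finitely many points of $A_*$. By the choice of $A_*$, they differ at only finitely many points of $D$. Given $X\in\cA$, apply this to $A=X\cup A_*$.
\end{proof}

\subsection{A global lifting}

\begin{proposition}\label{P.global}
Assume $\OCAT$. Let $\psi\colon\cP(\bbN^2)\to(\PNF)^\bbN/\cJ$ be a surjective homomorphism with kernel $\cI\otimes\Fin$. Then $\psi$ is trivial on $\bbN^2$.
\end{proposition}

\begin{proof}
Let $D=\bbN^2$, with an ordering of type $\omega$. By Proposition~\ref{P.local}, $\cA=\cA(\psi)$ is thick. Let $\gamma_j$ be given by Proposition~\ref{P.unif}, and let $e_j(n)$ be the least $d$ such that $n\in\gamma_j(d)$, if there is one. Then $e_j$ is finite-to-one. Let $\theta(X)$ be the class of $(e_j^{-1}[X])_j$. For $Y\in\cA$ we have $\theta(Y)\leq\psi(Y)\leq\theta(D)$.

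First, $\theta(X)\leq\psi(X)$ for every $X$. Otherwise $E_j=e_j^{-1}[X]\setminus\psi_j(X)$ is infinite for a positive set of $j$. By Lemma~\ref{L.thick}(2), some $Y\subseteq X$ in $\cA$ has infinite intersection with $e_j[E_j]$ for all these $j$. Then $\theta(Y)\not\leq\psi(X)$, although $\theta(Y)\leq\psi(Y)\leq\psi(X)$.

Second, $\theta(Y)=\psi(Y)$ for $Y\in\cA$. This is because $\psi(Y)\leq\theta(Y)\vee\theta(D\setminus Y)$, and $\theta(D\setminus Y)\leq\psi(D\setminus Y)$ is disjoint from $\psi(Y)$.

Finally, suppose that $\psi(X)\setminus\theta(X)\neq0$. By surjectivity this element is $\psi(X')$ for some positive $X'\subseteq X$. By Lemma~\ref{L.thick}(3), $X'$ has a positive subset $Y\in\cA$. Then $0\neq\psi(Y)=\theta(Y)\leq\theta(X)$ and $\psi(Y)\leq\psi(X')$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
By Proposition~\ref{P.global}, the isomorphism is induced by $X\mapsto e^{-1}[X]$, where $e(j,n)=e_j(n)$. The complement of the domain of $e$ is in $\cJ\otimes\Fin$, so we may extend $e$ arbitrarily to $\bbN^2$. The same holds for the inverse isomorphism. Now apply Lemma~\ref{L.Katetov}.
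\end{proof}

\section{Applications}\label{S.app}

\subsection{Ultrapowers of $\PNF$}
Call $E\subseteq\bbN^2$ \emph{$\cU$-null} if $E_i$ is finite for $\cU$-most $i$.

\begin{lemma}\label{L.column}
Let $\cU$ and $\cV$ be ultrafilters and let $R_j\subseteq\bbN^2$. Suppose that $R_j$ is infinite for $\cV$-most $j$, and that for each $\cU$-null $E$ the set $R_j\cap E$ is finite for $\cV$-most $j$. Then $R_j$ meets only finitely many columns for $\cV$-most $j$, and so it has an infinite column. If the $h(j)$-th column of $R_j$ is infinite for $\cV$-most $j$, then $h(\cV)=\cU$.
\end{lemma}

\begin{proof}
There is a set $E$ with all columns finite that has infinite intersection with every $R_j$ that meets infinitely many columns. This proves the first assertion. If $S\notin\cU$, then $S\times\bbN$ is $\cU$-null, and so $h(j)\notin S$ for $\cV$-most $j$.
\end{proof}

\begin{proposition}\label{P.PNF}
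Assume $\OCAT$. For every isomorphism $\Phi\colon(\PNF)^\cU\to(\PNF)^\cV$ there are a Rudin--Keisler isomorphism $h$ and bijections $\pi_j$ between cofinite subsets of $\bbN$ such that $X\mapsto(\pi_j^{-1}[X_{h(j)}])_j$ lifts $\Phi$.
\end{proposition}

\begin{proof}
Take $e_j$ from Proposition~\ref{P.global} and apply Lemma~\ref{L.column} to their ranges $R_j$. Doing the same for $\Phi^{-1}$ gives $h'$ such that $h'(\cU)=\cV$. By Lemma~\ref{L.Katetov}, every $h$ as in Lemma~\ref{L.column} is inverse to $h'$ on a set in $\cV$. In particular, the first and the last infinite column of $R_j$ have the same index $h(j)$ for $\cV$-most $j$.

For these $j$ we have $e_j(n)=(h(j),\pi_j(n))$ for all but finitely many $n$, where $\pi_j$ is finite-to-one. Thus, up to re-indexing by $h$, $\Phi$ is the ultraproduct of the endomorphisms of $\PNF$ given by $Y\mapsto\pi_j^{-1}[Y]$. By \L o\'s's Theorem, $\cV$-most of them are automorphisms. Injectivity means that $\pi_j$ has cofinite range. Surjectivity implies that only finitely many fibers of $\pi_j$ have more than one point.
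\end{proof}

\subsection{Second-order arithmetic}
Let $\bbA$ be the two-sorted structure $(\bbN,\cP(\bbN),+,\cdot,\in)$.

\begin{proposition}\label{P.arith}
Assume $\OCAT$. Every isomorphism $\Phi\colon\bbA^\cU\to\bbA^\cV$ is of the form $a\mapsto a\circ h$ for some $h$ such that $h(\cV)=\cU$.
\end{proposition}

\begin{proof}
Finiteness is definable in $\bbA$, so $\Phi$ induces an isomorphism $(\PNF)^\cU\to(\PNF)^\cV$. Let $h$ and $\pi_j$ be as in Proposition~\ref{P.PNF}. After re-indexing, we may assume that $\cU=\cV$ and $h$ is the identity. We need to prove that $\Phi$ is the identity.

If $r\colon\bbN\to\bbN$ is definable, then $\Phi$ commutes with $Y\mapsto r^{-1}[Y]$. If $r$ is also finite-to-one, it follows that for every sequence $(X_j)$ we have
\[
(r\circ\pi_j)^{-1}[X_j]=^*(\pi_j\circ r)^{-1}[X_j]\qquad\text{for $\cV$-most }j.
\]
By Lemma~\ref{L.separate}, for $\cV$-most $j$ the functions $r\circ\pi_j$ and $\pi_j\circ r$ agree at all but finitely many points. Taking $r(n)=n+1$ gives $\pi_j(n)=n+c_j$ for large $n$. Taking $r(n)=2n$ then gives $c_j=0$. Hence, for every $X=(X_j)$, we have $\Phi(X)_j=^*X_j$ for $\cV$-most $j$.

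Now let $r$ be a definable surjection with infinite fibers, and apply this to $(r^{-1}[X_j])_j$. We get $r^{-1}[\Phi(X)_j]=^*r^{-1}[X_j]$, and therefore $\Phi(X)_j=X_j$, for $\cV$-most $j$. So $\Phi$ fixes all sets. Since it fixes the singletons, it fixes all numbers.
\end{proof}

\subsection{Reduced products over arbitrary ideals}
The following is a form of the notion introduced in \cite[\S2]{DFV}. An isomorphism $\Phi\colon\prod_n\cM_n/\cI\to\prod_n\cN_n/\cJ$ is \emph{coordinate-respecting} if there is an isomorphism $\alpha\colon\cP(\bbN)/\cI\to\cP(\bbN)/\cJ$ that, for all $a$ and $b$, sends the class of $\{i\mid a(i)\neq b(i)\}$ to the class of $\{j\mid\Phi(a)(j)\neq\Phi(b)(j)\}$. For ultraproducts this is automatic.

\begin{definition}
Let $\cC$ be a class of structures in a finite language, in which all relation symbols have nonempty interpretations. We call $\cC$ \emph{uniformly coded} if there are formulas that do the following in every $\cM\in\cC$. The first defines a nonempty set of tuples, called \emph{frames}. With any frame $p$ as a parameter, the others define an interpretation in $\cM$ of a copy of $\bbA$, and a surjection $c_p$ from its sort of sets onto $\cM$.
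\end{definition}

Since $\bbA$ has no automorphisms other than the identity, we regard $c_p$ as a map $\cP(\bbN)\to\cM$.

\begin{theorem}\label{T.coded}
Assume $\OCAT$. Suppose that all $\cM_n$ and $\cN_n$ belong to one uniformly coded class, and let $\cI$ and $\cJ$ be arbitrary ideals on $\bbN$. Then every coordinate-respecting isomorphism $\Phi\colon\prod_n\cM_n/\cI\to\prod_n\cN_n/\cJ$ is trivial.
\end{theorem}

\begin{proof}
Let $\cV$ range over the ultrafilters disjoint from $\cJ$, and let $\cU$ be the ultrafilter that corresponds to $\cV$ under $\alpha$. A statement holds for almost all $j$ if and only if it holds for $\cV$-most $j$ for every such $\cV$.

The map $\Phi$ induces a bijection $\Phi_\cV\colon\prod_n\cM_n/\cU\to\prod_n\cN_n/\cV$ that preserves the functions. It also preserves the relations in both directions, because a tuple that satisfies a relation modulo $\cU$ can be changed outside a set in $\cU$ to satisfy it everywhere, and likewise for $\cV$. Thus $\Phi_\cV$ is an isomorphism.

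Choose frames $p_i$ in $\cM_i$, and let $(q_j)$ represent the image of $(p_i)$ under $\Phi$. By \L o\'s's Theorem, $q_j$ is a frame for almost all $j$. Let $a(i)$ be a tuple in $\cM_i$ that represents the number $i$ with respect to $p_i$. For almost all $j$, the tuple $\Phi(a)(j)$ represents a number $h(j)$ with respect to $q_j$.

Each $\Phi_\cV$ induces an isomorphism $\bbA^\cU\to\bbA^\cV$, which sends the class of the identity function to the class of $h$. By Proposition~\ref{P.arith}, this isomorphism is composition with $h$, and $h(\cV)=\cU$. Since $h$ does not depend on $\cV$, for every sequence $(X_i)$ in $\cP(\bbN)$ we have
\begin{equation}\label{eq.code}
(\forall^\cJ j)\quad\Phi\bigl((c_{p_i}(X_i))_i\bigr)(j)=c_{q_j}(X_{h(j)}).
\end{equation}
Moreover, $S\mapsto h^{-1}[S]$ induces $\alpha$. The same argument applies to $\Phi^{-1}$, so by Lemma~\ref{L.Katetov} we may assume that $h$ is a Rudin--Keisler isomorphism.

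We claim that $\theta_j\colon c_{p_{h(j)}}(X)\mapsto c_{q_j}(X)$ is a well-defined isomorphism $\cM_{h(j)}\to\cN_j$ for almost all $j$. Otherwise, since the language is finite, there are a positive set $Z$ and a single atomic formula that, for each $j\in Z$, takes different truth values on some pair of corresponding tuples. As $h$ is injective, the codes of these tuples can be assembled into sequences. Then \eqref{eq.code} contradicts the fact that $\Phi_\cV$ is an isomorphism, for any $\cV$ that contains $Z$. By \eqref{eq.code}, $h$ and $(\theta_j)$ witness that $\Phi$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.ideals}]
We first check that every isomorphism is coordinate-respecting. It suffices that the relation
\[
\{i\mid a(i)\neq b(i)\}\cap\{i\mid c(i)\neq d(i)\}\in\cI
\]
be defined by one formula in all reduced powers. Indeed, every subset of $\bbN$ has the form $\{i\mid a(i)\neq b(i)\}$, and disjointness determines the order of $\cP(\bbN)/\cI$. For a field the relation is $(a-b)(c-d)=0$. For $\Sym(\bbN)$ it says that all conjugates of $ab^{-1}$ commute with $cd^{-1}$, because every nontrivial normal subgroup of $\Sym(\bbN)$ has trivial centralizer.

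It remains to check that each of the two structures forms a uniformly coded class. This is classical, and we recall the definitions.

In $(\bbR,+,\cdot,\bbZ)$ no parameters are needed. The set $\bbN$ is definable, and so is exponentiation on it. The digits of a real are therefore definable, and a set $X$ can be represented by $\sum_{n\in X}4^{-n}$. Let $c$ send a set that codes a Dedekind cut to the corresponding real, and every other set to $0$.

In $\Sym(\bbN)$ the transpositions are the involutions $t$ such that $(tt')^6=1$ for all conjugates $t'$ of $t$. A point is represented by two noncommuting transpositions that move it, and the action on points is interpretable (see \cite{Sh73}). Every set of points is the union of the fixed-point sets of two permutations, so we can quantify over such sets.

A frame consists of a permutation $\sigma$ with a single orbit and a representative of a point. This condition is first-order, and a frame identifies the points with $\bbZ$ and $\sigma$ with the successor function. Addition is definable because the translations form the centralizer of $\sigma$. The order and divisibility are definable by quantifying over sets, and multiplication is definable from these (\cite{Rob}). Let $c_p$ send a set that codes the graph of a permutation of $\bbZ$ to that permutation, and every other set to the identity. Theorem~\ref{T.coded} now applies.
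\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.ultra}]
Triviality, and with it (1), is given by Proposition~\ref{P.PNF} and Theorem~\ref{T.ideals}. For an automorphism, $h(\cU)=\cU$, so $h$ is the identity on a set in $\cU$ by \cite{Kat}. Then (2) follows from Proposition~\ref{P.PNF}, (3) from the rigidity of the field $\bbR$, and (4) from the fact that all automorphisms of $\Sym(\bbN)$ are inner (\cite{SU}).
\end{proof}

For countable structures we obtain a characterization of the trivial isomorphisms. A relation on an ultraproduct is \emph{internal} if it is an ultraproduct of relations on the factors.

\begin{corollary}
Assume $\OCAT$. An isomorphism between ultraproducts, over ultrafilters on $\bbN$, of countably infinite structures in a finite language is trivial if and only if it and its inverse send internal binary relations to internal binary relations.
\end{corollary}

\begin{proof}
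The condition is clearly necessary. If it holds, then the isomorphism extends to the ultraproducts of the structures $(\cM_n,\cP(\cM_n^2),\in)$, viewed as one-sorted. These form a uniformly coded class, whose frames are the orderings of $\cM_n$ of type $\omega$. Theorem~\ref{T.coded} applies. (Its proof does not need the relations to be nonempty when the ideals are maximal.)
\end{proof}

\section{Ultrapowers of the Calkin algebra}\label{S.Calkin}

This section proves Theorem~\ref{T.Calkin}. Isomorphic ultrafilters clearly give isomorphic ultrapowers.

If $\ess a>\eta$, then $bav=1$ for an isometry $v$ and some $b$ with $\|b\|\leq1/\eta$. Hence the kernel of $\cB(H)^\cU\to\cQ(H)^\cU$ is the unique maximal ideal, and $\cB(H)^\cU\cong\cB(H)^\cV$ implies $\cQ(H)^\cU\cong\cQ(H)^\cV$.

Assume $\OCAT$ and fix an isomorphism $\Phi\colon\cQ(H)^\cU\to\cQ(H)^\cV$. By symmetry and Lemma~\ref{L.Katetov}, it suffices to find $h$ such that $h(\cV)=\cU$. We will construct sets $R_j$ as in Lemma~\ref{L.column}.

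\subsection{Approximate representations}
For $X\subseteq\bbN^2$ let $P(X)\in\cQ(H)^\cU$ be the class of $(P_{X_i})_i$. It vanishes exactly when $X$ is $\cU$-null. Choose projections $p_j(X)\in\cB(H)$ that represent $\Phi(P(X))$, and let $u_j(X)=1-2p_j(X)$. These are symmetries, that is, self-adjoint unitaries, and
\[
\lim_{j\to\cV}\ess{u_j(X)u_j(Y)-u_j(X+Y)}=0 .
\]
Let $\e=10^{-3}$, write $a\approx_\eta b$ for $\|a-b\|\leq\eta$, and fix a countable dense set $\cK_0$ of compact operators.

Apply Proposition~\ref{P.Borel}, with $\e/16$, to a tree-like family whose members have all columns infinite (Lemma~\ref{L.thick}(3)). Replace each resulting map $\Theta$ by the maps $X\mapsto\operatorname{sgn}\operatorname{Re}(1-2\Theta(X)+k)$, for $k\in\cK_0$, with the convention $\operatorname{sgn}0=1$. We obtain $A\subseteq\bbN^2$ with all columns infinite, and a countable set $\cT$ of Borel maps from $\cP(A)$ to the symmetries, with the following property. For comeager many $X\subseteq A$, for $\cV$-most $j$, some $\Theta\in\cT$ satisfies $u_j(X)\approx_\e\Theta(X)$.

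Choose a countable $M$ that contains $A$, $\cT$, $\cK_0$, and this comeager set. Fix a generic $X_0\subseteq A$ and $\Theta_j\in\cT$ such that $u_j(X_0)\approx_\e\Theta_j(X_0)$ for $\cV$-most $j$. Call $Y\subseteq A$ \emph{good} if $(X_0,Y)$ is generic. The good sets form a comeager family.

Let $Y$ be good. For $\cV$-most $j$ there are $\Theta,\Theta'\in\cT$ and $k\in\cK_0$ such that $u_j(Y)\approx_\e\Theta(Y)$ and
\[
\Theta_j(X_0)\Theta(Y)\approx_{4\e}\Theta'(X_0+Y)+k .
\]
By (G1), for all large enough $m$ this estimate holds on a comeager set $C\in M$ of pairs in the box $(X_0+G_m)\times(Y+G_m)$. Therefore
\begin{equation}\label{eq.box}
\Theta_j(X')\Theta(Y')\approx_{8\e}\Theta_j(X'')\Theta(Y'')
\end{equation}
whenever $(X',Y')$ and $(X'',Y'')$ are in $C$ and $X'+Y'=X''+Y''$.

We first use this for one fixed good set, and denote the resulting $m$ by $m_j$. For $g\in G_{m_j}$, \eqref{eq.box} gives
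\[
\Theta_j(X')\Theta_j(X'+g)\approx_{8\e}\Theta(Y'+g)\Theta(Y')
\]
for comeager many $(X',Y')$ in the box. By the Kuratowski--Ulam theorem there is a unitary $\rho_j(g)$ such that
\begin{equation}\label{eq.rho}
\Theta_j(X')\Theta_j(X'+g)\approx_{8\e}\rho_j(g)\quad\text{for comeager many }X'\in X_0+G_{m_j}.
\end{equation}
Extend $\rho_j$ to $\cP(A)$ by $\rho_j(X)=\rho_j(X\setminus m_j)$. For the exceptional $j$ let $\rho_j=1$. By \eqref{eq.rho},
\[
\rho_j(X)\rho_j(Y)\approx_{24\e}\rho_j(X+Y),\qquad\rho_j(\emptyset)\approx_{8\e}1,\qquad\rho_j(X)^2\approx_{32\e}1 .
\]
By the spectral theorem, $\|\rho_j(X)-1\|<1$ implies $\|\rho_j(X)-1\|\leq32\e$. It follows that
\[
N_j=\{X\subseteq A\mid\|\rho_j(X)-1\|<1\}
\]
is a subgroup of $\cP(A)$, and that
\begin{equation}\label{eq.coset}
\rho_j(X)\approx_{1/2}\rho_j(Y)\ \Longrightarrow\ X+Y\in N_j\ \Longrightarrow\ \rho_j(X)\approx_{56\e}\rho_j(Y).
\end{equation}

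The group $N_j$ is closed. Indeed, suppose that $g_k\in N_j\cap G_{m_j}$ and $g_k\to g$. For comeager many $X'\in X_0+G_{m_j}$ we have $\Theta_j(X'+g_k)\to\Theta_j(X'+g)$ weakly, and $\Theta_j(X')\Theta_j(X'+g_k)\approx_{40\e}1$ for all $k$. Hence $\rho_j(g)\approx_{48\e}1$.

Define
\[
R_j=\{d\in A\mid\{d\}\notin N_j\}.
\]
For $E\subseteq A$, the closed subgroup $N_j\cap\cP(E)$ of $\cP(E)$ is open if $R_j\cap E$ is finite, and nowhere dense otherwise.

\begin{lemma}\label{L.rho}
There is a countable set $\Omega$ of unitaries such that for every good $Y$, for $\cV$-most $j$, some $c\in\Omega$ satisfies $u_j(Y)\approx_{41\e}\rho_j(Y)c$.
\end{lemma}

\begin{proof}
Let $\Omega=\{\rho_j(Y_1)\Theta(Y_1)\mid j\in\bbN,\ Y_1\in M\cap\cP(A),\ \Theta\in\cT\}$. Given $Y$ and $j$, take $\Theta$, $m\geq m_j$, and $C$ as in \eqref{eq.box}. The set of $Y'\in Y+G_m$ such that $\{X'\mid(X',Y')\in C\}$ is comeager in $X_0+G_m$ belongs to $M$, and it is comeager in $Y+G_m$. It therefore contains both $Y$ and some $Y_1\in M$.

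Let $g=Y+Y_1\in G_m$. Choose $X'$ as in \eqref{eq.rho} such that $(X',Y)$ and $(X'+g,Y_1)$ are in $C$. Then
\begin{align*}
u_j(Y)\approx_\e\Theta(Y)&\approx_{8\e}\Theta_j(X')\Theta_j(X'+g)\Theta(Y_1)\\
&\approx_{8\e}\rho_j(g)\Theta(Y_1)\approx_{24\e}\rho_j(Y)\rho_j(Y_1)\Theta(Y_1).\qedhere
\end{align*}
\end{proof}

\subsection{Recovering the ultrafilter}
The next two lemmas verify the assumptions of Lemma~\ref{L.column}, and so complete the proof of Theorem~\ref{T.Calkin}.

\begin{lemma}
If $E$ is $\cU$-null, then $R_j\cap E$ is finite for $\cV$-most $j$.
\end{lemma}

\begin{proof}
We may assume $E\subseteq A$. Let $\Omega_1=\{cc'^*+k\mid c,c'\in\Omega,\ k\in\cK_0\}$. Suppose that $R_j\cap E$ is infinite and $w\in\Omega_1$. By \eqref{eq.coset}, the set $\{g\subseteq E\mid\rho_j(g)\approx_{108\e}w\}$ is included in one coset of $N_j\cap\cP(E)$, so it is nowhere dense in $\cP(E)$. Fix $g\subseteq E$ outside all of these countably many sets.

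Choose $Y$ such that $Y$ and $Y+g$ are good. Since $P(Y)=P(Y+g)$, Lemma~\ref{L.rho} gives, for $\cV$-most $j$, some $c,c'\in\Omega$ such that
\[
\ess{\rho_j(Y+g)c'-\rho_j(Y)c}\leq83\e .
\]
Then $\ess{\rho_j(g)-cc'^*}\leq107\e$, so $\rho_j(g)$ is within $108\e$ of $\Omega_1$. By the choice of $g$, the set $R_j\cap E$ is finite for these $j$.
\end{proof}

\begin{lemma}
The set $R_j$ is infinite for $\cV$-most $j$.
\end{lemma}

\begin{proof}
Otherwise $N_j$ has finite index for $\cV$-most $j$. By \eqref{eq.coset} and Lemma~\ref{L.rho}, there is a countable set $\Omega_2$ of unitaries such that for every good $Y$, the operator $u_j(Y)$ is within $97\e$ of $\Omega_2$ for $\cV$-most $j$. Every $X\subseteq A$ is a sum of two good sets. Hence, for $\cV$-most $j$, the projection $p_j(X)$ is within $98\e$, in essential norm, of the countable set $\{(1-ww')/2\mid w,w'\in\Omega_2\}$.

Replace each member of this set by a projection within $98\e$ of it in essential norm, whenever there is one. We get a countable set $\Pi$ of projections such that for every $X\subseteq A$, for $\cV$-most $j$, some $p\in\Pi$ satisfies $\ess{p_j(X)-p}<1/5$.

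List all pairs of infinite-rank members of $\Pi$ as $(p^k,q^k)$, each pair infinitely often. Choose orthonormal sequences $(\zeta_k)$ and $(\zeta'_k)$ with $\zeta_k$ in the range of $p^k$ and $\zeta_k'$ in the range of $q^k$. Let $y$ be the partial isometry such that $y\zeta'_k=\zeta_k$ for all $k$. Then $\ess{pyq}=1$ for all infinite-rank $p,q\in\Pi$.

Let $(z_i)$ represent the preimage $z$, under $\Phi$, of the constant sequence $y$. For each $i$, alternately choose increasing sequences $(n_k)$ and $(n_k')$ in the infinite column $A_i$ such that
\[
|\langle z_i\delta_{n'_l},\delta_{n_k}\rangle|\leq2^{-k-l}\qquad\text{for all $k$ and $l$.}
\]
Let $X_i$ and $X_i'$ be their ranges. Then $P_{X_i}z_iP_{X'_i}$ is compact. The sets $X,X'\subseteq A$ with these columns thus satisfy $P(X)zP(X')=0$, while $P(X)$ and $P(X')$ are nonzero.

Applying $\Phi$, we get $\lim_{j\to\cV}\ess{p_j(X)yp_j(X')}=0$. On the other hand, for $\cV$-most $j$ the projections $p_j(X)$ and $p_j(X')$ have infinite rank. The members of $\Pi$ near them then have infinite rank too, and $\ess{p_j(X)yp_j(X')}\geq3/5$. This is a contradiction.
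\end{proof}

\section{Concluding remarks}\label{S.remarks}

Surjectivity cannot be dropped from Proposition~\ref{P.local}. Assume Martin's Axiom, let $B$ be a countable atomless subalgebra of $\PNF$, and let $\cV$ be an ultrafilter as in \cite{ER}. Then $\PNF$ embeds into the saturated algebra $B^\cV\subseteq(\PNF)^\cV$. The resulting homomorphism on $\cP(\bbN)$ is not trivial on any infinite set. Indeed, if the ranges of $\cV$-most $e_j$ are infinite, then some $X$ has $e_j^{-1}[X]$ outside $B$ for all these $j$.

Three problems are left open. First, Theorem~\ref{T.Calkin} recovers the ultrafilter but does not describe the isomorphisms. Does $\OCAT$ imply that all automorphisms of $\cQ(H)^\cU$ are inner? For principal $\cU$ this is the main result of \cite{FaCalkin}.

Second, do forcing axioms imply that there is \emph{some} nonprincipal ultrafilter for which the ultrapower of $(\bbN,+,\cdot)$ is rigid? By Proposition~\ref{P.arith}, under $\OCAT$ an automorphism of such an ultrapower that permutes the internal sets is the identity.

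Third, CH is an obstruction only for structures of cardinality at most $\fc$. Is some analogue of Theorem~\ref{T.ultra} for a larger structure, such as $\Sym(\omega_1)$, provable in ZFC?

\end{document}
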